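# Unconditional uniqueness of Ricci flow out of a neckpinch

Claude

*Autonomous unpublished manuscript*

**Abstract.** Angenent, Caputo and Knopf constructed a Ricci flow out of a rotationally symmetric neckpinch and left its uniqueness open. We prove, in every dimension at least three, that it is the only smooth Ricci flow on a closed manifold that attains these initial data away from the singularity. The competing flow is subject to no assumption on symmetry, curvature, noncollapsing, canonical neighborhoods or topology. The main step shows that a long Bryant neck which survives for a long time must be closed off by a Bryant cap.

## 1. Results

Throughout, $m=n+1\ge3$.

**Definition.** A *forward evolution* of a Riemannian $m$-manifold $(N,g_0)$ is a smooth Ricci flow $(M,g(t))_{0<t\le T}$ on a closed $m$-manifold, together with an open embedding $\iota:N\to M$. We require that $\iota(N)$ meet every component of $M$ and that $\iota^*g(t)\to g_0$ in $C^\infty_{\rm loc}(N)$ as $t\searrow0$. Nothing is assumed about $M\setminus\iota(N)$.

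Let $(N,g_0)$ be the regular part, at the singular time, of an Angenent–Knopf neckpinch on $S^{n+1}$ [AK], or one of its two components. The main theorem of [ACK] gives a forward evolution $(\bar M,\bar g)$, where $\bar M$ is obtained by adding a pole to each component of $N$.

**Theorem A.** *Let $(M,g,\iota)$ be any forward evolution of this $(N,g_0)$. Then $\iota$ extends to a diffeomorphism $\bar M\to M$ with $\iota^*g(t)=\bar g(t)$ whenever both flows are defined.*

Thus every forward evolution lives on one or two spheres, is rotationally symmetric, and has the asymptotic profile found in [ACK]. In particular, a pinched neck cannot reopen.

### Previous results

- [ACK] proves existence. It also shows that complete *rotationally symmetric* evolutions are compact and share the same leading asymptotics. Carson [Ca] extends existence to many other profiles and to asymmetric perturbations.
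- Bamler–Kleiner [BK] in dimension three, and Haslhofer [Ha] in higher dimensions, prove uniqueness among flows satisfying the *canonical neighborhood assumption*. Buttsworth–Hallgren–Zhang [BHZ] construct such flows from all closed rotationally symmetric data. These theorems require the high-curvature regions of the competitor to be modeled on $\kappa$-solutions.
- Flower–Lee–Schulze [FLS] prove uniqueness from singular data under lower curvature bounds and $|\mathrm{Rm}|\le C/t$. Here the curvature has size $|\log t|/t$.
- Bamler–Lai [BL] show that ancient cylindrical flows with dominant linear mode are exponentially asymptotic to a Bryant model. They identify the whole flow when it is a $\kappa$-solution. Chan–Lai [CL] use the positive mass theorem to show that a smooth complete steady gradient *soliton* asymptotic to $\mathbb R\times S^n$ is Bryant.

None of these results applies to our competitor, whose blow-ups are not known beforehand to be smooth, positively curved or self-similar.

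### The general theorem

The reference flow need not be symmetric either. Normalize the Bryant soliton to have scalar curvature $1$ at its tip.

**Definition.** A forward evolution $(\bar M,\bar g)$ is *Bryant-healing* if $\mathcal P=\bar M\setminus N$ is finite and the following holds. There is a continuous nondecreasing function $\theta$ with $\theta(0)=0$ and $t^q\le\theta(t)^2=o(t)$ as $t\searrow0$, for some $q$, such that for each $o\in\mathcal P$:

- **(H1)** For $t_i\searrow0$ and $\theta_i=\theta(t_i)$, the flows $\theta_i^{-2}\bar g(t_i+\theta_i^2t)$, pointed at $o$, converge smoothly to the eternal Bryant flow pointed at its tip.
- **(H2)** Let regular points $(x_i,t_i)$ tend to $(o,0)$, with $t_i\equiv0$ or $d_{t_i}(x_i,o)/\theta(t_i)\to\infty$. Then $R_i=\bar R(x_i,t_i)\to\infty$, $\theta(t_i)^2R_i\to0$, and $(R_i\bar g(t_i),x_i)$ converges smoothly to a round cylinder $\mathbb R\times S^n$.

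**Theorem B.** *If $(N,g_0)$ has a Bryant-healing forward evolution $(\bar M,\bar g)$, then the conclusion of Theorem A holds for every forward evolution of $(N,g_0)$.*

Section 3 proves the cap theorem, Theorem C. Section 4 shows that a competitor agrees closely with $\bar g$ along the neck. Sections 5 and 6 deduce Theorems B and A. We do not treat noncompact competitors; rotationally symmetric complete ones are excluded in [ACK].

## 2. Preliminaries

### The Bryant soliton

The following facts are standard; see [CL, §2]. The Bryant soliton $(B,g_B)$ has positive sectional curvature and bounded geometry, and
$$g_B=ds^2+\psi(s)^2g_{S^n},\qquad \mathrm{Rc}=\nabla^2z,\qquad R+|\nabla z|^2=1,\qquad z(\text{tip})=0 .$$
The Bryant flow is $\varphi_t^*g_B$, where $\varphi_t$ is the flow of $-\nabla z$. Let $a,b$ be the radial and tangential Ricci eigenvalues. As $s\to\infty$,
$$z'\to1,\quad \psi^2\sim2(n-1)s,\quad s\psi'/\psi\to\tfrac12,\quad R\sim \frac n{2s},\quad a\sim \frac n{4s^2}.$$
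The quantities $a$, $b$ and $z=G(A)$ are smooth functions of $A=|\nabla z|^2\in[0,1)$. They satisfy
$$a+nb=1-A,\quad a(0)=b(0)=\tfrac1m,\quad G'=\frac1{2a},\quad a+2Aaa'=a^2+nb^2. \tag{2.1}$$

Let $\lambda$ be the largest eigenvalue of the curvature tensor acting on symmetric 2-tensors. The first inequality below is a case of the Anderson–Chow estimate [AC, WC].

**Lemma 1.** *On the Bryant soliton and the round cylinder, $\lambda\le|\mathrm{Rc}|^2/R$ and $|\nabla R|^2\le5R^3/m^2$.*

*Proof.* We have $\mathrm{Rm}(h,h)=\sum_{i\ne j}K_{ij}(h_{ii}h_{jj}-h_{ij}^2)$ with $K_{ij}\ge0$. So $\lambda$ is the Perron eigenvalue of $(K_{ij})$, namely the larger root of $X^2-(b-a/n)X-a^2/n$. The other root is nonpositive. At $X=|\mathrm{Rc}|^2/R>0$ the polynomial equals $a^2(b-a)^2/R^2\ge0$. This proves the first inequality.

The second is trivial on the cylinder. On $B$ put $x=a/R$ and $y=A/R$, so that $|\nabla R|^2=4x^2yR^3$. By (2.1), $x(0)=1/m$ and
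$$y(1+y)(x^2)_y=\mathcal F(y,x):=-xy(1-2x)+(1-x)(1-mx)/n .$$
Let $p=5/(5+y)$ and $X=p/m$. For $y>0$,
$$\begin{aligned}y(1+y)(X^2)_y-\mathcal F(y,X)&=yX\Big[1-2X-2X\tfrac{1+y}{5+y}-\tfrac{m(1-X)}{5n}\Big]\\&\ge yX\big[0.7-\tfrac pm(3.7-1.6p)\big]>0.\end{aligned}$$
Hence an interval on which $x>X$ cannot begin at a positive $y$. It cannot begin at $0$ either, because $\partial_x\mathcal F<0$ near $(0,1/m)$. Thus $4x^2y\le4X^2y\le5/m^2$. ∎

### Cited estimates

We use standard parabolic theory, Shi's estimates, Hamilton's compactness theorem, and the following results for closed Ricci flows.

**Pseudolocality** [Pe, §10], [Lu]. For each $v>0$ there is $\epsilon>0$ with this property. Suppose that at time $t'$ the ball $B(x,\rho)$ has $|\mathrm{Rm}|\le\rho^{-2}$ and volume at least $v\rho^m$. Then $|\mathrm{Rm}|\le(\epsilon\rho)^{-2}$ on $B_t(x,\epsilon\rho)$ for $0\le t-t'\le(\epsilon\rho)^2$.

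**Heat kernel bounds** [Ba, §§4, 5, 7, 8, 10, 11], [HN]. Suppose $R\ge-1$ on $[-1,0]$. Let $d\nu_t=K\,dV_t$ be the conjugate heat kernel based at $(y,0)$. For $0<\tau<1$ set
$$\mathcal N_y(\tau)=-\int K\log K\,dV_{-\tau}-\tfrac m2\log(4\pi\tau)-\tfrac m2 .$$

- **(B1)** $\mathcal N_y(\tau)$ is $C(\tau)$-Lipschitz in $y$. Also $\mathrm{Vol}\,B_0(y,\sqrt\tau)\le C\tau^{m/2}e^{\mathcal N_y(\tau)}$ and $K(\cdot,-\tau)\le C\tau^{-m/2}e^{-\mathcal N_y(\tau)}$.
- **(B2)** At time $-\tau$, $\int|\nabla K|^2/K\,dV\le C(\tau)$ and $\mathrm{Var}_{\nu}(f)\le2\tau\int|\nabla f|^2d\nu$.
- **(B3)** If $0<f<1$ solves the heat equation for $t>-\tau$, then $|\nabla\, \mathsf E^{-1}(f)|\le\tau^{-1/2}$ at time $0$. Here $\mathsf E(x)=(4\pi)^{-1/2}\int_{-\infty}^xe^{-s^2/4}ds$.
- **(B4)** If $\mathcal N_y(\tau)\ge-\epsilon_m$, then $|\mathrm{Rm}|\le\rho^{-2}$ on $B_0(y,\rho)\times[-\rho^2,0]$, where $\rho=\epsilon_m\sqrt\tau$.

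## 3. A Bryant neck has a Bryant cap

In $B$, write $\mathcal C[\alpha,\beta]=\{\alpha\le z\le\beta\}$, $\Sigma_\ell=\{z=\ell\}$ and $V(\ell)=\mathrm{Vol}\{z\le\ell\}$. Fix $z_0>0$. A closed Ricci flow $(M,g(t))_{0\le t\le Z}$ has a *Bryant collar of length $Z$* if there is a smooth family of embeddings $\Phi_t:\mathcal C[z_0,Z]\to M$ with
$$\partial_t\Phi_t=d\Phi_t(\nabla^Bz),\qquad\sum_{j\le5}|\nabla^j(\Phi_t^*g(t)-g_B)|_{g_B}\le e^{-4z/5}. \tag{3.1}$$

**Theorem C.** *Let $(M_i,g_i)$ have Bryant collars of lengths $Z_i\to\infty$. There are sets $\mathcal G_i\subset[0,Z_i]$ with $|\mathcal G_i|/Z_i\to1$ such that, for any $t_i\in\mathcal G_i$, the following holds along a subsequence.*

*For every large $\ell$ and all large $i$, there is a local diffeomorphism $\Psi_i:\{z\le Z_i\}\to M_i$, equal to $\Phi_{i,t_i}$ on $\{z\ge\ell+1\}$, such that*
$$|\Psi_i^*g_i(t_i)-g_B|\le e^{-c\ell}\quad\text{on }\{z\le\ell+1\}.$$
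*The constant $c>0$ is independent of $\ell$ and $i$.*

We show that the cap is almost a soliton and has at most Bryant's volume. We then map it onto Bryant's cap by a 1-Lipschitz map of degree one.

We suppress the index $i$ and identify the collar with its image. The collar is simply connected. Passing to a component and to the orientation cover, we may therefore assume that $M$ is connected and oriented compatibly with $\Phi_t$.

In the collar, the heat operator is $\Box=\partial_t-\nabla^Bz\cdot\nabla-\Delta$. After increasing $z_0$,
$$(\Delta+\nabla z\cdot\nabla)e^{-3z/4}\le-\tfrac18e^{-3z/4}, \tag{3.2}$$
with $\nabla z$ taken in either metric. For $t\ge\sqrt Z$ we have $R\ge-m/(2t)\ge-\frac12$.

### Step 1. The flow is almost a soliton at most times

We use a version of Perelman's $\mathcal F$-functional [Pe] with boundary. Take $L$ large with $5L+2\le Z$. Let $\Omega$ be $M$ with the interior of $\mathcal C[L,L+1]$ removed. We do not assume that the collar separates $M$. At each time $t\ge\sqrt Z$, solve
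$$4\Delta w=(R+1)w\ \text{ in }\Omega,\qquad w|_{\Sigma_L}=e^{L/2},\qquad w|_{\Sigma_{L+1}}=e^{-L/2}.$$
Then $w$ is positive and subharmonic. Put
$$u=2\log w,\quad d\mu=e^udV,\quad \mathrm{div}_\mu=e^{-u}\,\mathrm{div}\,e^u,\quad E=\mathrm{Rc}-\nabla^2u .$$
The equation and the contracted Bianchi identity give
$$2\Delta u+|\nabla u|^2=R+1,\qquad \mathrm{div}_\mu E=0. \tag{3.3}$$
We claim that
$$\sum_{j\le2}|\nabla^j(u-z)|\le Ce^{-3z/4}\ \text{ on }\mathcal C[z_0+1,L],\qquad|\nabla u|+|\nabla^2u|\le C\ \text{ on }\Sigma_{L+1}. \tag{3.4}$$

The function $f=we^{-z/2}$ satisfies $\Delta f+\langle\nabla z,\nabla f\rangle=O(e^{-4z/5})f$. Let $\epsilon(z)=e^{-3(z-z_0)/4}$. By (3.2), for large $z_0$, the function $1-\epsilon$ is a subsolution and $1+4\epsilon$ is a supersolution. Hence $f\ge1-\epsilon$.

Also $w\le\Theta W$ on $\mathcal C[z_0,L]$, where $W=e^{z/2}(1+4\epsilon)$ and $\Theta=\max(1,\max_{\Sigma_{z_0}}w/W)$. If $\Theta>1$, subharmonicity on $\Omega\setminus\{z_0+1<z\le L\}$ gives
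$$\Theta W(z_0)\le\max\big(\Theta W(z_0+1),e^{-L/2}\big).$$
This is false, since $e^{1/2}+4e^{-1/4}<5$. Thus $|f-1|\le4\epsilon$.

On $\mathcal C[L+1,Z]$, the function $e^{-L/2}+e^{L/2+(z-Z)/4}$ is an upper barrier for $w$. So $w\le2e^{-L/2}$ on $\mathcal C[L+1,L+2]$. Schauder estimates now give (3.4).

Let $I(t)=\int_\Omega(4|\nabla w|^2+(R+1)w^2)\,dV$. Since $I=4\oint w\,\partial_\nu w$, we have $0\le I\le C(L)$. Extend $\nabla^Bz$ from a neighborhood of $\mathcal C[L,L+1]$ to a vector field $Y_t$ on $M$, and use its flow to fix $\Omega$. The metric then varies by
$$\dot g=-2E+\mathcal L_{Y-\nabla u}g .$$
Because $w$ is critical for fixed boundary values, we may differentiate $I$ with $w$ held fixed. Integrating by parts and using (3.3),
$$I'=-\int\langle E,\dot g\rangle d\mu+\oint\mathcal B_{g,u}(\dot g)=2\int|E|^2d\mu-2\oint E(Y-\nabla u,\nu)e^u+\oint\mathcal B_{g,u}(\dot g),$$
where
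$$\mathcal B_{g,u}(k)=\big(\mathrm{div}\,k(\nu)-\partial_\nu\mathrm{tr}\,k-k(\nabla u,\nu)+\mathrm{tr}\,k\,\partial_\nu u\big)e^u\,d\mathrm{Area}.$$

The terms on $\Sigma_{L+1}$ are $O(L^{n/2}e^{-L})$. On $\Sigma_L$, each of $E$, $Y-\nabla u$, $\dot g$ and $\nabla\dot g$ is $O(e^{-3L/4})$. Up to an error $O(L^{n/2}e^{-L/2})$, the terms there therefore equal
$$\oint_{\Sigma_L}\mathcal B_{g_B,z}(\dot g)=\frac d{dt}\oint_{\Sigma_L}\mathcal B_{g_B,z}(g-g_B).$$
Integration in time yields
$$\int_{\sqrt Z}^Z\int_\Omega|E|^2\,d\mu\,dt\le C(L)+CZe^{-L/3}.$$

Let $L=L_i\to\infty$ so slowly that the right side is $o(Z_i)$. Chebyshev's inequality gives sets $\mathcal G_i\subset[\sqrt{Z_i}+1,Z_i]$, of relative measure tending to one, on which $\int_{t-1}^t\int|E|^2d\mu\,dt\to0$ uniformly.

Given $t_i\in\mathcal G_i$, translate $t_i$ to $0$. Along a subsequence, $\|E\|_{L^2(\mu)}\to0$ for almost every $t\in(-1,0)$. Call these times *good*.

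### Step 2. An upper bound for the volume

The gradient comparison below is an integral version of the comparisons for exact solitons in [Br] and [CL]. The resulting volume inequality is analogous to that of [BH] for Ricci-flat ALE spaces.

Fix a good time and a large $\ell$. Put
$$\delta=e^{-\ell/2},\qquad\Omega_\ell=\Omega\setminus\{\ell<z\le L\},\qquad\chi=\min(1,(u+2)_+).$$
Then $\chi=1$ on $\mathcal C[z_0+1,L]$, and $\chi=0$ near $\Sigma_{L+1}$. We prove that
$$\limsup_i\int_{\Omega_\ell}\chi\,dV\le(1+C\delta)V(\ell),\qquad\int_{\Omega_\ell}\big(|\nabla\chi|+|\nabla\chi|^2\big)dV\to0, \tag{3.5}$$
with $C$ independent of $\ell$. Other constants in this step may depend on $\ell$. Integrals are over $\Omega_\ell$, and boundary terms on $\Sigma_{L+1}$ tend to zero by (3.4).

Set $A=|\nabla u|^2$ and $\kappa=\mathrm{tr}E$. From (3.3) and Bochner's formula,
$$\mathrm{div}_\mu\nabla u=\Delta u+A=1+\kappa,\qquad A=1-R+2\kappa\le2+2|\kappa|,$$
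$$\mathrm{div}_\mu\big(\tfrac12\nabla A-\kappa\nabla u\big)=|\nabla^2u|^2+E(\nabla u,\nabla u)-\kappa(1+\kappa).$$
These relations bound, in turn, $\mu(\Omega_\ell)$, $\|A\|_{L^2(\mu)}$ and $\|\nabla^2u\|_{L^2(\mu)}$.

Let $\phi(u,A)$ be a fixed bounded Lipschitz function that is independent of $A$ for $A\ge1$ and vanishes on $\Sigma_\ell$. Then $|\nabla\phi||\nabla u|$ is bounded in $L^2(\mu)$. Testing the two divergence identities gives
$$\int\big(\phi+\langle\nabla\phi,\nabla u\rangle\big)d\mu\to0, \tag{3.6}$$
$$\int\big(\phi|\nabla^2u|^2+\tfrac12\langle\nabla\phi,\nabla A\rangle\big)d\mu\to0. \tag{3.7}$$
Call a sequence of sets *negligible* if the integral of $(1+|\nabla^2u|^2)\,d\mu$ over them tends to zero. Such sets can be discarded in (3.6) and (3.7), since the integrands are $O(1+\kappa^2+|\nabla^2u|^2)$.

*(a) A bound for $A$.* By (3.4), there are $A_0<A_1<1$ with $A<A_0$ on $\Sigma_\ell$. Let $\phi(A)$ rise linearly from $0$ at $A_0$ to $1$ at $A_1$, and be constant elsewhere. Both terms in (3.7) are nonnegative, so both integrals tend to zero. In particular $\|\nabla\phi\|_2\to0$, and (3.6) gives $\int\phi\,d\mu\to0$. Thus $\{A\ge A_1\}$ is negligible.

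*(b) A bound for $u$.* Let $c_1=(1-A_1)^2/(2m)$. On $\{A\le A_1\}$,
$$\tfrac12|\nabla^2u|^2\ge(1-A+\kappa)^2/(2m)\ge c_1-|\kappa| .$$
Let $\phi$ be a similar ramp function of $Q_0=\frac12\min(A,1)-c_1u$, beginning above the values of $Q_0$ on $\Sigma_\ell$. Subtracting $c_1$ times (3.6) from (3.7) gives
$$\int_{A\le A_1}\big(\tfrac12\phi|\nabla^2u|^2+\phi'|\nabla Q_0|^2\big)d\mu\to0 .$$
Again (3.6) gives $\int\phi\,d\mu\to0$. Also $u\le\ell+1$ by subharmonicity of $w$. So, off a negligible set, $(u,A)$ lies in a fixed rectangle $\mathcal R=[-C,\ell+1]\times[0,A_1]$.

*(c) The sharp comparison.* Evaluate the functions $a,b,G$ of (2.1) at $A=|\nabla u|^2$. Set
$$Q=G(A)-u,\qquad\mathcal T=bg+\frac{a-b}A\,du\otimes du,\qquad\beta(A)=\frac{2(a-b)}A-2a'.$$
The coefficients are smooth at $A=0$. Moreover,
$$a\nabla Q=\tfrac12\nabla A-a\nabla u,\qquad\Delta u=a+nb+\kappa,\qquad|\mathcal T|^2=a^2+nb^2 .$$
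The inequality $|\nabla^2u|^2\ge2\langle\nabla^2u,\mathcal T\rangle-|\mathcal T|^2$ and (2.1) therefore give
$$|\nabla^2u|^2-a-a'\langle\nabla A,\nabla u\rangle\ge a\beta\langle\nabla Q,\nabla u\rangle+2b\kappa. \tag{3.8}$$

Let $\eta(A)>0$ solve $\eta'=-\beta G'\eta$. Put $P(Q)=(e^{H(Q-\delta)}-1)_+$, where $H=1+\max_{[0,A_1]}|\beta|$. On $\Sigma_\ell$ we have $Q=O(\ell^2e^{-3\ell/4})<\delta$. Hence $\phi=\eta P$, $a\phi$ and $(Q-\delta)_+$ extend from $\mathcal R$ to admissible test functions.

Subtract (3.6) for $a\phi$ from (3.7) for $\phi$. By (3.8) and $\nabla u=G'\nabla A-\nabla Q$, the integrand over $\mathcal R$ is at least
$$a\langle\beta\phi\nabla u+\nabla\phi,\nabla Q\rangle-C|\kappa|=a\eta(P'-\beta P)|\nabla Q|^2-C|\kappa|.$$
Since $P'-\beta P\ge1$ for $Q>\delta$, the gradient of $(Q-\delta)_+$ tends to zero in $L^2$ over $\mathcal R$. Apply (3.6) to this function. Off a set of $\mu$-measure $o(1)$, we obtain
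$$A\le A_1\quad\text{and}\quad0\le G(A)\le u+2\delta. \tag{3.9}$$
In particular $\mu\{u\le-1\}\to0$, which proves the second part of (3.5).

*(d) The volume.* For $s>0$ let $\xi(s)=V(s)\big/\int_{\{z\le s\}}e^zdV_B$, and put $\xi=1$ for $s\le0$. The denominator is the flux of $e^z\nabla z$ through $\Sigma_s$. The coarea formula gives, for $s>0$,
$$\xi+G^{-1}(s)\,\xi'=e^{-s},\qquad-C\xi\le\xi'\le0 .$$
Integrate $\mathrm{div}_\mu(\xi(u+2\delta)\nabla u)=\xi(1+\kappa)+\xi'A$. By (3.4), the flux through $\Sigma_\ell$ is at most $(1+C\delta)V(\ell)$.

Where (3.9) holds, $\xi+\xi'A\ge e^{-u-2\delta}$. The remaining set and the term $\xi\kappa$ contribute $o(1)$. Since $e^{-u}d\mu=dV$ and $\chi\,dV\le e^2d\mu$, this proves (3.5).

### Step 3. A Lipschitz map to the Bryant soliton

For $p<1$, consider maps $F_t:M\to B$ solving
$$\partial_tF=\Delta_{g(t),g_B}F-p^2(\nabla z)\circ F. \tag{3.10}$$
This flow preserves the bound $\mathrm{Lip}\,F\le p$, by a computation used in [BB, LT, FLS]. Indeed, let $\lambda_1\ge\lambda_2\ge\cdots$ be the singular values of $dF$. Bochner's formula and $\nabla^2z=\mathrm{Rc}_B$ give, in the barrier sense,
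$$\Box\lambda_1^2\le2\lambda_1^2\sum_{j>1}K^B_{1j}(\lambda_j^2-p^2)\le C\lambda_1^2(\lambda_1^2-p^2)_+ .$$
The function $y=z\circ F$ then satisfies
$$\Box y=-p^2|\nabla z|^2-\mathrm{tr}\,F^*\mathrm{Rc}_B\in[-p^2,0].$$
So the image stays bounded, and $F$ exists as long as $g$ does.

Fix a large $s_0$ and a small $\epsilon>0$, and take $p$ close to $1$. Set
$$\gamma=\sqrt{1-p},\qquad s_*=(1-\epsilon)s_0\gamma^{-2},\qquad T_p=(1-3\epsilon)s_0\gamma^{-2}.$$
For large $i$, define $F$ at time $-T_p$ on the collar by $(s,\omega)\mapsto(\rho(s),\omega)$, where
$$\rho(s)=p(s-s_0+e^{-s/2})_+\qquad(s_0-1\le s\le s_*).$$
Beyond $s_*$, let $\rho$ decrease to zero with slope $-\frac12$. Send the rest of $M$ to the tip.

This map has Lipschitz constant less than $p$. Radially, $|\rho'|<p(1-e^{-4z/5})$. Tangentially, since $\log\psi$ is concave and increasing, it suffices to check on $[s_0-1,s_*]$ that
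$$\frac{s\psi'}\psi\big((1-p)s+ps_0-pe^{-s/2}\big)>-s\log p+2se^{-4z/5}.$$
Suppose this fails along a sequence $p\to1$.

- If $s$ stays bounded, then in the limit the left side is at least $(s_0-1)/4>1$ and the right side is at most $1$.
- If $s\to\infty$ and $(1-p)s\to d$, then $d<s_0$, and the two sides tend to $(d+s_0)/2$ and $d$.

Both cases are contradictions. Since the inequalities are strict, we may smooth $\rho$.

The function $s-z(s)$ is increasing and $o(s)$. Hence
$$z(\rho(s))\ge z(ps)-ps_0\ge p(z(s)-s_0)-(1-p)(s-z(s)).$$
For $p$ close to $1$, we thus have $y\ge p(z-s_0)-\epsilon$ initially on $\mathcal C[z_0,z_*]$, where $z_*=z(s_*)$.

On $\mathcal C[z_0,z_*]\times[-T_p,0]$ consider
$$\underline y=p(z-s_0)-\epsilon+p(1-p)(t+T_p)-C_1e^{-3z/4}-\epsilon e^{\gamma(z+(1+2\gamma)t)}.$$
We have $\Box z=-1+O(e^{-4z/5})$. For $\gamma\le\frac1{20}$, we also have $\Box e^{\gamma(z+(1+2\gamma)t)}\ge-Ce^{-3z/4}$. By (3.2), a large $C_1$, independent of $\epsilon$ and $p$, makes $\Box\underline y\le-p^2$ and makes $\underline y\le0$ at $z_0$.

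At $z_*$, the last term has size at least $\epsilon e^{\epsilon s_0/\gamma}>z_*$, so $\underline y\le0$ there as well. The maximum principle gives $y\ge\underline y$.

For fixed large $\ell$, it follows that $F_t(\Sigma_\ell)$ never meets the tip. Its winding number about the tip therefore remains one. Let $\epsilon\to0$ and $p\to1$ slowly as $i\to\infty$. We obtain 1-Lipschitz solutions of (3.10) such that, for each fixed large $\ell$, all large $i$, and $t\in[-1,0]$,
$$z\circ F>\ell-\delta\ \text{ on }\Sigma_\ell,\qquad F|_{\Sigma_\ell}\text{ has winding number one.} \tag{3.11}$$
The set $F(\Sigma_\ell)$ has bounded diameter and contains points with antipodal angles. Since $\psi\to\infty$, it stays in a bounded part of $B$.

### Step 4. The Jacobian tends to one in measure

Let $J\in[-1,1]$ be the signed Jacobian of $F$ at a good time. As in [FLS], we compare degree and volume.

Choose a radial cutoff $0\le\vartheta\le1$ on $B$, equal to one for $z\le\ell-2\delta$ and zero for $z\ge\ell-\delta$. Let $\alpha$ be the bounded rotationally invariant $n$-form with $d\alpha=\vartheta\,dV_B$. Stokes' theorem, (3.5) and (3.11) give
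$$\int_{\Omega_\ell}\chi(\vartheta\circ F)J\,dV=\int_{\Sigma_\ell}F^*\alpha-\int_{\Omega_\ell}d\chi\wedge F^*\alpha\ \longrightarrow\ \int_B\vartheta\ge(1-C\delta)V(\ell).$$
Since $1-(\vartheta\circ F)J\ge\frac12(1-J)$, (3.5) gives $\limsup\int_{\Omega_\ell}\chi(1-J)\,dV\le C\delta V(\ell)$. The left side increases with $\ell$, while the right side tends to zero. So, for every $\ell$,
$$\int_{\Omega_\ell}\chi(1-J)\,dV\to0. \tag{3.12}$$

### Step 5. Regularity

Let $x_i$ be the image of a fixed point of $\Sigma_{z_0+2}$. Let $y_i$ be any points at bounded $g_i(0)$-distance from $x_i$, and let $d\nu_t=K\,dV_t$ be based at $(y_i,0)$.

Fix a good time $t=-\tau$. By (B1) and the volume lower bound at $x_i$, we have $K\le C_2$ at this time, with $C_2\ge1$ independent of $i$.

*The kernel concentrates where (3.12) applies.* Let $\mathcal K=\mathcal C[z_0+1,z_0+3]$. Solve the heat equation from time $-\tau$, starting with a fixed bump function supported in $\mathcal K$. Comparison with the Dirichlet problem in the collar bounds its value at $(x_i,0)$ from below. By (B3), the same holds at $(y_i,0)$. Thus $\nu_t(\mathcal K)\ge c>0$.

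By (B2), every Lipschitz $f$ vanishing on $\mathcal K$ now satisfies
$$\int f^2d\nu_t\le C\int|\nabla f|^2d\nu_t .$$
Taking $f=d_t(\cdot,\mathcal K)$ gives $\nu_t(\mathcal C[\ell,L+1])\le C\ell^{-2}$.

Next extend $\chi$ across $\mathcal C[L,L+1]$ as $L+1-z$, and take $f=1-\chi$. By (3.5) and $K\le C_2$, we get $\int(1-\chi)^2d\nu_t\to0$. Combining these facts with (3.12),
$$\int_M(1-J)\,d\nu_t\to0\qquad\text{at every good time.} \tag{3.13}$$

*The image of the kernel converges.* Pass to a subsequence with $F_0(y_i)\to y_\infty\in B$. Let $\xi$ solve $\partial_t\xi=\Delta\xi+\langle\nabla z,\nabla\xi\rangle$ on $B\times[-\tau,0]$, with smooth compactly supported initial data. The singular values of $dF$ lie in $[0,1]$, so
$$|\Box(\xi\circ F)|\le C(1-p)+C(1-J).$$
Integrate against $d\nu_t\,dt$, and use (3.13) and dominated convergence. It follows that $F_*\nu_{-\tau}$ converges weakly to $K_B\,dV_B$. Here $K_B$ is the conjugate heat kernel of the Bryant flow based at $(y_\infty,0)$, transported to $(B,g_B)$.

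We upgrade this to $L^1$ convergence. Let $f_i$ be the density of $F_*(J\nu_{-\tau})$. For a compactly supported vector field $X$ with $|X|\le1$, Stokes' theorem and (B2) give
$$\Big|\int_Bf_i\,\mathrm{div}X\Big|=\Big|\int_MdK\wedge F^*(i_XdV_B)\Big|\le\int_M|\nabla K|\le C .$$
By BV compactness, $f_i\to K_B$ in $L^1_{\rm loc}$. Since $\|f_i\|_1\le1=\|K_B\|_1$, the convergence holds in $L^1$. By (3.13), the density $\hat f_i$ of $F_*(\nu_{-\tau}|_{\{J\ne0\}})$ also tends to $K_B$ in $L^1$.

*The entropy is almost Euclidean.* The area formula and $|J|\le1$ give $K\le\min(\hat f_i\circ F,C_2)$ almost everywhere on $\{J\ne0\}$. Also $\nu_{-\tau}\{J=0\}\to0$. Apply Fatou's lemma to the nonnegative functions $\hat f_i\log\big(C_2/\min(\hat f_i,C_2)\big)$. This yields
$$\limsup_i\int_MK\log K\le\int_BK_B\log K_B .$$
Thus $\liminf\mathcal N_{y_i}(\tau)$ is at least the Nash entropy of the Bryant flow at $y_\infty$ and scale $\tau$. That entropy tends to $0$ as $\tau\to0$. Choose a small good $\tau$. Then (B4) bounds the curvature on a backward parabolic neighborhood of $(y_i,0)$ of fixed size.

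Since the points $y_i$ were arbitrary, $(M_i,g_i(0),x_i)$ subconverges smoothly to a complete manifold $M_\infty$. Parabolic regularity gives uniform local derivative bounds for $F$. On these parabolic neighborhoods, $J$ is equicontinuous and $\nu_t$ concentrates at $y_i$ as $t\nearrow0$, uniformly in $i$. So (3.13) gives $J(y_i,0)\to1$.

The maps $F_0$ therefore subconverge smoothly to a local isometry $M_\infty\to B$. It is an isometry, since $M_\infty$ is complete and $B$ is simply connected.

### Step 6. Gluing

Put $\Upsilon=F_0\circ\Phi_0$ on $\mathcal C[\ell-1,\ell+2]$. For large $i$, we have $\Upsilon^*g_B-g_B=O(e^{-4\ell/5})$ in $C^4$.

On $B$ we have $z=G(1-R)$, and $G',G''$ grow polynomially in $z$ by (2.1). Comparing scalar curvatures gives $z\circ\Upsilon-z=O(e^{-c\ell})$ in $C^1$. The angular part $\omega'$ of $\Upsilon$ consequently satisfies $\omega'^*g_{S^n}=g_{S^n}+O(e^{-c\ell})$.

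So $\partial_z\omega'$ is exponentially small. On each level sphere, $\omega'$ is a covering of $S^n$, hence a diffeomorphism. It preserves distances, and hence inner products in $\mathbb R^m$, up to $O(e^{-c\ell})$. Thus $\Upsilon$ is $O(e^{-c\ell})$-close in $C^0$ to an element of $O(m)$. Composing $F_0$ with its inverse, we may take this element to be the identity.

The second derivatives of $\Upsilon$ are bounded. Interpolation gives the same closeness in $C^1$, with a smaller $c$. Using a cutoff, choose a map $\tilde\Upsilon$, equally close to the identity, that equals the identity for $z\le\ell$ and equals $\Upsilon$ near $\Sigma_{\ell+1}$.

Define $\Psi_i=F_0^{-1}\circ\tilde\Upsilon$ on $\{z\le\ell+1\}$, using the inverse provided by Step 5. Set $\Psi_i=\Phi_0$ elsewhere. This proves Theorem C. ∎

## 4. The competitor along the neck

Assume the hypotheses of Theorem B, and identify $N$ with $\iota(N)$. Norms, derivatives and volumes refer to $\bar g$ unless marked otherwise. Put $r=(\bar R+C_0)^{-1/2}$, where $C_0$ is chosen so that $\bar R+C_0\ge1$.

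By (H1), (H2) and compactness, $\bar g$ has bounded geometry of all orders at scale $r$. Moreover, $r\to0$ exactly at $\mathcal P\times\{0\}$, and
$$r\ge c\theta,\qquad|\nabla r|+|\partial_tr^2|\le C. \tag{4.1}$$
For every small $\epsilon>0$, there are $\Lambda$ and $r_0$ such that all points of $\{\Lambda\theta\le r\le4r_0\}$ are centers of $\epsilon$-necks, with
$$|\nabla r|\le\epsilon,\qquad\partial_tr^2\le-1/n. \tag{4.2}$$

Following Kotschwar [Ko], define on $N$
$$h=g-\bar g,\quad\Gamma=\nabla^g-\nabla,\quad S=\mathrm{Rm}_g-\mathrm{Rm}_{\bar g},\quad\mathfrak e=|h|^2+r^2|\Gamma|^2+r^4|S|^2,$$
with curvature regarded as a $(3,1)$-tensor.

Suppose that in some region $\frac12\bar g\le g\le2\bar g$ and $r^2|\mathrm{Rm}_g|+r^3|\nabla^g\mathrm{Rm}_g|\le C$. Subtracting the evolution equations gives
$$|\partial_th|\le C|S|,\qquad|\partial_t\Gamma|\le C(|\nabla S|+r^{-3}\sqrt{\mathfrak e}),$$
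$$\partial_tS=\nabla_j\big(g^{jk}\nabla_kS+O(r^{-3}\sqrt{\mathfrak e})\big)+O(r^{-4}\sqrt{\mathfrak e}).$$
For a Lipschitz $\phi$ with spatially compact support in this region, integration by parts and Young's inequality give
$$\frac d{dt}\int\mathfrak e\phi^2\le\int\mathfrak e\big(2\phi\,\partial_t\phi+2.1\,|\nabla\phi|_g^2+Cr^{-2}\phi^2\big). \tag{4.3}$$

**Proposition 2.** *There are $\Lambda_1,t_0>0$ such that, for all $j$ and $\beta$,*
$$r^j|\nabla^jh|\le C_{j,\beta}(\theta/r)^\beta\qquad\text{on }\{r\ge\Lambda_1\theta,\ t\le t_0\}.$$

*Proof.* We use a semi-local maximum principle in the spirit of [BK]. Choose, in order, a large $\beta$, a small $\epsilon$, corresponding $\Lambda$ and $r_0$, and a small $t_0$. The constants $c,C,\eta$ in (i)–(iii) do not depend on these choices.

For small $\delta>0$, put $\sigma=r/(\Lambda\theta+\delta)$. The set $\{\sigma\ge1,\ t\le t_0\}$ is compact in $N\times[0,t_0]$. Take $t_0$ so small that $r$ changes by at most $r_0/4$ along worldlines. If $\sigma(x,t)\ge1$ and $r(x,t)\le3r_0$, then (4.2) gives, for $t'\le t$,
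$$r(x,t')^2\ge r(x,t)^2+\frac{t-t'}n,\qquad\frac{\sigma(x,t')}{\sigma(x,t)}\ge\frac{r(x,t')}{r(x,t)}. \tag{4.4}$$

The two flows have the same Taylor series at $t=0$. On $\{r\ge r_0/2\}$, every derivative of $h$ is therefore $O(t^k)$ for all $k$. Since $\sigma^{-1}\ge t^{q/2}$, the smallness estimates below hold on that set once $t_0$ is small, uniformly in $\delta$.

Let $t_1\in(0,t_0]$ be maximal such that $\mathfrak e\le10^{-2}$ on $\{\sigma\ge2,\ t\le t_1\}$. We work at times $t\le t_1$.

*(i) Bounds on a larger set.* There is $\eta>0$ such that on $\{\sigma\ge2-4\eta,\ r\le3r_0\}$,
$$\tfrac12\bar g\le g\le2\bar g,\qquad\mathfrak e\le C,\qquad r^{j+2}|(\nabla^g)^j\mathrm{Rm}_g|\le C_j. \tag{4.5}$$
To see this, let $r=r(x,t)$ and $t'=\max(0,t-\tau r^2)$, with $\tau$ small and fixed. If $t'>0$ and $\eta,\epsilon\ll\tau$, then (4.2) and (4.4) give $\sigma\ge2$ on $B_{t'}(x,r)$. So $g(t')$ has controlled curvature and volume there.

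Apply pseudolocality to the closed flow $g$, then Shi's estimates, and integrate $\partial_tg$ and $\partial_t\Gamma$. If $t'=0$, apply pseudolocality from times tending to zero, and use Shi's estimates with initial derivative bounds.

*(ii) Decay in the mean.* On $\mathcal U=\{\sigma\ge2-3\eta,\ r\le2r_0\}$, set
$$\mathcal E(x,t)=r^{-m}\int_{B_t(x,r)}\mathfrak e .$$
Suppose $\sigma(x,t)\ge2-2\eta$ and $r=r(x,t)\le r_0$. Let $t'=\max(0,t-r^2)$ and $U=B_t(x,Dr)$. Apply (4.3) on $[t',t]$ with the time-independent function $\phi=(e^{-d_t(x,\cdot)/r}-e^{-D})_+$. The neck has linear volume growth, so Gronwall's inequality gives
$$\mathcal E(x,t)\le C\sup_U\mathcal E(\cdot,t')+CDe^{-2D}\sup_{U\times[t',t]}\mathcal E,$$
with $C$ independent of $D$.

The first term vanishes if $t'=0$. Otherwise, (4.4) gives $\sigma\ge(1+c)\sigma(x,t)$ on $U\times\{t'\}$. Throughout $U\times[t',t]$ we have $\sigma\ge(1-D\epsilon)\sigma(x,t)$. Taking $D$ and $\beta$ large, and then $\epsilon$ small, we get
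$$(\sigma^\beta\mathcal E)(x,t)\le\tfrac12\sup_{\mathcal U}\sigma^\beta\mathcal E .$$
The supremum is finite because $\delta>0$. At every other point of $\mathcal U$, either $\sigma<2-2\eta$ or $r>r_0$. Hence
$$\mathcal E\le C\zeta^\beta,\qquad\zeta:=(2-2\eta)/\sigma .$$

*(iii) Closing the bootstrap.* Put $D_j=(\nabla^g)^j\mathrm{Rc}_g-\nabla^j\mathrm{Rc}_{\bar g}$. By (4.5), the tensors $h$, $S$ and $D_j$ have bounded gradients at scale $r$. Also
$$D_{j+1}=\nabla D_j+\Gamma*(\nabla^g)^j\mathrm{Rc}_g. \tag{4.6}$$
Average against a bump function of radius $\varrho r$, integrating by parts in (4.6). This gives
$$|h|+r^2|S|+r^3|D_1|\le C(\varrho+\varrho^{-m/2-1}\mathcal E^{1/2}).$$
Optimizing in $\varrho$ bounds the left side by $C\zeta^{\beta'}$, where $\beta'=\beta/(m+4)$.

Since $|\partial_t\Gamma|\le C(|D_1|+r^{-3}|h|)$, the function $f=r|\Gamma|$ satisfies, along worldlines,
$$\partial_tf\le Cr^{-2}(f+\zeta^{\beta'}),\qquad f(0)=0. \tag{4.7}$$
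By (4.2) and the monotonicity of $\theta$, the function $\log\zeta$ increases at rate at least $r^{-2}/(2n)$. For large $\beta$, comparison gives $f\le\zeta^{\beta'}$.

Thus $\mathfrak e\le C\zeta^{2\beta'}$ on $\{\sigma\ge2\}$. There $\zeta\le1-\eta$, so $\mathfrak e\le10^{-3}$ for large $\beta$. Hence $t_1=t_0$.

*(iv) All orders.* Let $\delta\to0$, and fix the region obtained for one admissible $\beta$. Applying the result for larger $\beta$, and using boundedness on the rest of the region, gives $\mathfrak e=O((\theta/r)^\beta)$ for every $\beta$. The averaging argument and (4.6) give the same decay for every $r^{j+2}|D_j|$.

Finally, $\partial_t\nabla^jh+2D_j$ is a sum of terms that each contain one of $h,\dots,\nabla^jh$, and it is linear in $\nabla^jh$. By induction, $f=r^j|\nabla^jh|$ satisfies
$$\partial_tf\le r^{-2}\big(C_jf+C_{j,\beta}(\theta/r)^\beta\big).$$
The comparison used for (4.7) finishes the proof. ∎

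## 5. Proof of Theorem B

### Producing collars

Take $t_i\searrow0$ and $o\in\mathcal P$. Rescale both flows as in (H1), and pull them back by the convergence maps for $\bar g$. Since $\theta(t)^2\bar R(o,t)\to1$, (H1) also gives $\theta(t_i+\theta_i^2t)/\theta_i\to1$ locally uniformly in $t$.

Write $z$ for $z\circ\varphi_t$, so that $\partial_tz=-|\nabla z|^2$. By Proposition 2, the competitors subconverge to a Ricci flow on $\{z\ge z_0,\ t\in\mathbb R\}$. Its difference $h$ from the Bryant flow decays, with all derivatives, faster than every power of $z$, uniformly in time.

We improve this to exponential decay with an explicit rate; compare [BL]. Inequality (4.3) holds in the limit, with $r^{-2}=R\le C/z$. For large $Y$ and $t\le0$, apply it to $\phi=\chi_0(z)e^W$, where $\chi_0$ rises from $0$ to $1$ on $[z_0,z_0+1]$ and
$$W=\min\{0.9(z-Y)+t/100,\ \beta\log(z/Y)\}.$$
This is allowed because $\phi$ grows only polynomially.

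On the first branch, $2\partial_tW+2.1|\nabla W|_g^2+Cr^{-2}\to-0.079$ as $z\to\infty$. On the second, the same quantity is at most $(C-\beta)/z+3\beta^2/z^2$. Both are negative if $\beta$, and then $z_0$, are large. Therefore
$$\frac d{dt}\int\mathfrak e\phi^2\le Ce^{-1.8Y+t/50}.$$
The integral tends to zero as $t\to-\infty$, by dominated convergence. So $\int_{z\ge Y}\mathfrak e\le Ce^{-1.8Y}$ at time $0$, and by translation at every time. Interpolation gives $|\nabla^jh|\le C_je^{-0.85z}$.

Increase $z_0$, and let $Z_i\to\infty$ slowly. The rescaled competitors then have Bryant collars of length $Z_i$ at each $o\in\mathcal P$. The embeddings are the convergence maps composed with $\varphi_{-t}$. We can also arrange that the convergence of $\bar g$, and of $\theta/\theta_i$, is uniform for $z\le Z_i$ and $0\le t\le Z_i$.

### A global comparison map

Since $\mathcal P$ is finite, the sets $\mathcal G_i$ from Theorem C for the different points have a common element. Let $t_i'\to0$ be the corresponding unrescaled time. Define $\Psi:\bar M\to M$ by Theorem C on the tip regions $\{z\le\ell+1\}$, and by $\iota$ elsewhere. It is a local diffeomorphism of closed manifolds.

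Fix $x\in N$. The images of the tip regions have diameters tending to zero, and their boundaries leave every compact subset of $\iota(N)$. Hence $\iota(x)$ has exactly one preimage for large $i$. Every component of $M$ contains such a point, so $\Psi$ is a diffeomorphism.

On the tip regions, $\theta/r\ge c\ell^{-1/2}$ and the metric error is $O(e^{-c\ell})$. Elsewhere, (H1) and (H2) give $\theta/r\le C\ell^{-1/2}$, and Proposition 2 bounds the error by $C(\theta/r)^3$. Let $\ell\to\infty$ slowly. We obtain diffeomorphisms $\Psi_i$, eventually equal to $\iota$ on each compact subset of $N$, with
$$|\Psi_i^*g(t_i')-\bar g(t_i')|\le\epsilon_i\big(\theta(t_i')/r\big)^{11/5},\qquad\epsilon_i\to0. \tag{5.1}$$

### Stability

We use a power of the scalar curvature as a barrier, following [AC, BK]. Let $\omega=e^{Ht}r^{-11/5}$. Then
$$\frac{(\partial_t-\Delta)\omega}\omega=H+2.2\,r^2|\mathrm{Rc}|^2-0.11\,r^4|\nabla R|^2 .$$
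On the two models, where $r^{-2}=R$, Lemma 1 shows that the last two terms together are at least
$$2\lambda+\Big(\frac{0.2}m-\frac{0.55}{m^2}\Big)R .$$
The coefficient of $R$ is positive because $m\ge3$. Use (H1) and (H2) near $\mathcal P\times\{0\}$, and take $H$ large to handle the remaining compact set. This gives
$$(\partial_t-\Delta)\omega\ge(2\lambda+cr^{-2})\omega\quad\text{everywhere.} \tag{5.2}$$

Let $\tilde g=\bar g+h$ be the Ricci–DeTurck flow with background $\bar g(t)$, starting from $\Psi_i^*g(t_i')$. Its standard equation [BK, Appendix A] gives, while $|h|$ is small,
$$(\partial_t-\tilde g^{jk}\nabla_j\nabla_k)|h|^2\le-(2-C|h|)|\nabla h|^2+4\lambda|h|^2+Cr^{-2}|h|^3 .$$
By Kato's inequality, where $h\ne0$,
$$(\partial_t-\tilde g^{jk}\nabla_j\nabla_k)|h|\le2\lambda|h|+Cr^{-2}|h|^2+C\big|\nabla|h|\big|^2 .$$

Set $\omega_i=2\epsilon_i\theta(t_i')^{11/5}\omega$. By (4.1) and the monotonicity of $\theta$, we have $\omega_i\le C\epsilon_i$ for $t\ge t_i'$. Initially $|h|<\omega_i$, by (5.1). At a first contact, $|\nabla|h||=|\nabla\omega_i|\le C|h|/r$, so (5.2) gives
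$$0\le(\partial_t-\tilde g^{jk}\nabla_j\nabla_k)(|h|-\omega_i)\le(C\epsilon_i-c)r^{-2}|h| .$$
This is impossible for large $i$. Hence $|h|\le C\epsilon_i$, and $\tilde g$ exists on the whole remaining time interval.

We have $\tilde g(t)=(\Psi_i\circ\chi_{i,t}^{-1})^*g(t)$, where $\chi_{i,t}$ is generated by the DeTurck vector field. On each compact subset of $N$, interior estimates bound this field by $C|\nabla h|\le C\epsilon_i(t-t_i')^{-1/2}$. So $\chi_{i,t}\to\mathrm{id}$ locally uniformly on $N$.

For fixed $t>0$, the $(1+C\epsilon_i)$-bi-Lipschitz maps $\Psi_i\circ\chi_{i,t}^{-1}$ therefore converge to an isometry $(\bar M,\bar g(t))\to(M,g(t))$ that extends $\iota$. It is smooth by the Myers–Steenrod theorem. It is independent of $t$ because $N$ is dense. ∎

## 6. Proof of Theorem A

We check that the flow $\bar g=ds^2+\psi^2g_{S^n}$ of [ACK] is Bryant-healing, with $\theta=\sqrt{t/|\log t|}$. We use three of its known properties.

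1. Before and after the singular time, $|\psi_s|\le1$ and $\psi^2|\mathrm{Rm}|+|\partial_t\psi^2|\le C$. See [AK] and [ACK, §2].
2. Near the new pole, $\psi$ is increasing and $v=\psi_s^2$ lies between the barriers of [ACK, Theorem 3 and §5]. Consequently
$$v\le C\big(\theta^2/\psi^2+|\log\psi|^{-1}+|\log t|^{-1}\big).$$
Also $v\to\mathfrak B(\sigma/(n-1))$ locally uniformly in $\sigma=\psi/\theta$, where $\mathfrak B(\sigma)\sim\sigma^{-2}$ is the Bryant profile.
3. $|\mathrm{Rm}|\le C\theta^{-2}$. See [ACK, §6.2].

The limiting profile in (2) has $\psi\psi_s\to n-1$, so it is that of $g_B$. By (2), (3) and Hamilton's compactness theorem, the rescalings in (H1) subconverge to an eternal flow of bounded curvature. Each slice is $g_B$, pointed at its tip. Uniqueness for complete flows of bounded curvature [CZ] identifies the limit with the Bryant flow. This proves (H1).

For a sequence as in (H2), property (1) gives $\psi_i=\psi(x_i,t_i)\to0$. Monotonicity of $\psi$ and (H1) give $\theta(t_i)/\psi_i\to0$. By (2), $\psi_s\to0$ on every ball of radius $D\psi_i$ about $x_i$.

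The flows before and after the singular time join to a smooth flow on $N$. So (1) and Shi's estimates bound all curvature derivatives at scale $\psi_i$, even when $t_i=0$. The rescaled slices therefore converge smoothly to the cylinder, and $R_i\sim n(n-1)\psi_i^{-2}$. This proves (H2), and Theorem A follows from Theorem B. ∎
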